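\documentclass[12pt]{article}
\usepackage{theorem}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rm}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
}

\newcommand{\ra}{\rightarrow}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Proj}{\mathrm{Proj}\,}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
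\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\oM}{\overline{M}}
\newcommand{\ocM}{\overline{\mathcal M}}

\title{Log canonical models of the moduli space\\ of curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper describes the log canonical models of the moduli space of curves of large genus, including the canonical model, outside a subset of arbitrarily high codimension.

For $g\ge 24$ the moduli space is of general type \cite{HaMu,EH}. Hassett \cite{Ha}, following ideas developed with Keel, proposed to approach its canonical model through the varieties
$$\oM_g(\alpha)=\Proj \oplus_{m\ge 0}\Gamma(\ocM_g,m(K_{\ocM_g}+\alpha\delta)),\qquad \alpha\in\bQ\cap[0,1].$$
The aim was to show that $\oM_g(0)$ exists and to say what it parametrizes. He also observed that the first of these models hardly depend on $g$.

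Existence follows from \cite{BCHM}. The second problem has been attacked one critical value of $\alpha$ at a time. In arbitrary genus there are modular descriptions for $\alpha>2/3-\epsilon$ \cite{HH1,HH2,AFSW}; see also \cite{TV}. The program is complete in genus at most four (see \cite{ADLW}), and \cite{AFS} gives predictions for smaller $\alpha$. Smyth \cite{Sm} computed the analogous models of $\ocM_{1,n}$ and proposed them as a guide to what happens along the boundary of $\ocM_g$.

We treat all $\alpha$ at once. Think of a stable curve as a smooth curve $Y$, whose components have large genus, to which some pointed curves $Z_i\in\ocM_{h_i,n_i}$ of small genus are attached. We construct projective schemes $S_{h,n}(\alpha)$, {\em independent of $g$}, such that a point of $\oM_g(\alpha)$ consists of
\begin{itemize}
\item a smooth curve $Y$, with disjoint finite subsets $P_i$ of cardinality $n_i$;
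\item a point of $S_{h_i,n_i}(\alpha)$ for each $i$.
\end{itemize}
Given $k$, finitely many of these schemes describe $\oM_g(\alpha)$ in this way outside a subset of codimension $>k$, for all large $g$. This is Theorem~\ref{thm:main}. The points of $S_{h,n}(\alpha)$ take the place of singularities: $S_{0,2}$ stands for the node and, when $\alpha\le 9/11$, $S_{1,1}$ stands for the cusp.

The birational map is local as well. The fixed part of $K_{\ocM_g}+\alpha\delta$ is a sum of terms computed on the spaces $\ocM_{h_i,n_i}$ (Theorem~\ref{thm:local}). In particular, for general $Y$ the curve survives in $\oM_g(\alpha)$ exactly when each $Z_i$ survives in the corresponding model of $\ocM_{h_i,n_i}$. The contracted divisors and their multiplicities are independent of $g$ for $g$ large (Corollaries~\ref{cor:survive} and~\ref{cor:divisors}).

The proof has three ingredients. First, the fibres of the log canonical map are chains of rational curves, and these cannot move a general $Y$. This rests on a theorem of Farkas \cite{Fa1} about uniruled subvarieties, which we need to extend to symmetric products. Second, we transfer sections from one genus to another by replacing $Y$. The transfer involves choices, and the negativity lemma shows that they are harmless. Third, Landi's recent proof \cite{La} of Shokurov's bound on minimal log discrepancies controls the part of $\oM_g(\alpha)$ that is left over. It is used only for the codimension statement.

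We do not claim that the points of $S_{h,n}(\alpha)$ are curve singularities, so this is not the modularity principle of \cite{AFS}. Our constants are large and have not been optimized.

\

We work over $\bC$. Stacks are written $\ocM$ and their coarse spaces $\oM$. The classes $\lambda,\delta,\psi=\sum\psi_i$ and $\kappa=12\lambda-\delta$ live on the stacks. We fix $\alpha\in\bQ\cap[0,1]$ and put
$$D=13\lambda-(2-\alpha)(\delta-\psi)=K_{\ocM_{h,n}}+\alpha\delta+(1-\alpha)\psi$$
on $\ocM_{h,n}$. The Proj of its section ring is $\oM_{h,n}(\alpha)$. A curve {\em survives} if it lies outside the stable base locus of $D$ and the map to this model is a local isomorphism there. When $D$ is big, this means that it lies outside the augmented base locus \cite{BCL}. Multiples $mD$ are always taken sufficiently divisible.

\section{Rational curves}
\subsection{Automorphisms of stable curves}

Let $C$ be a stable curve, possibly disconnected, whose connected components have genus $\ge4$, and let $\sigma$ be an automorphism. Choose coordinates $u_j$ on the versal deformation space with $\sigma^*u_j=e^{2\pi i a_j}u_j$ and $0\le a_j<1$. Put $\age(\sigma)=\sum a_j$.

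An irreducible component $v$ is {\em fixed} if $\sigma$ is the identity on it, and {\em moved} otherwise. Let $h_v$ be the genus of its normalization, $P_v$ the set of points over the nodes, $n_v=|P_v|$, and $d_v=2h_v-2+n_v$. Let $d(\sigma)$ be the sum of the $d_v$ over the moved components.

For connected $C$ and $\sigma\neq1$ we have $\age(\sigma)\ge1$, unless $\sigma$ moves an elliptic tail attached to a fixed component \cite[Theorem 2]{HaMu}. We also need a bound that grows with $d(\sigma)$; compare \cite[\S3]{Fa1}.

\begin{lem}\label{lem:age}
We have $\age(\sigma)\ge d(\sigma)/101$, and at most $3d(\sigma)$ of the $a_j$ are nonzero.
\end{lem}
{\em proof:} As a representation of $\sigma$, the cotangent space is the sum of the spaces $\Gamma(\omega_v^2(P_v))$ and of one line for each node. The second assertion follows from $3h_v-3+2n_v\le 3d_v$.

Define the {\em loss} of a representation to be its dimension minus the real part of the trace. The total loss is $\sum(1-\cos2\pi a_j)\le 2\pi\,\age(\sigma)$. A node not preserved by $\sigma$ contributes $1$, which we divide equally between its branches. We claim that each moved component $v$ accounts for a loss $\ge d_v/4$, unless it is an invariant elliptic tail attached to a moved component.

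Suppose $v$ is not invariant. It contributes $3h_v-3+n_v$, which is $\ge d_v/2$ unless $(h_v,n_v)=(0,3)$. In that case one of its nodes is not preserved, since otherwise $v\cup\sigma v$ would be a connected component of genus two.

Suppose $v$ is invariant. There are at most $2h_v+2$ fixed points on its normalization; say $f$ of them lie in $P_v$. In the holomorphic Lefschetz formula these contribute $\zeta/(1-\zeta)$, of real part $-1/2$. The others contribute $\zeta^2/(1-\zeta)$, of real part $\le1/2$. The loss is therefore at least $d_v-2+f$, which suffices when $d_v\ge3$. If $d_v\le 2$ we may assume that all nodes on $v$ are preserved, so $f\ge1$, and this settles $d_v=2$. If $d_v=1$ then $v$ is an elliptic tail, as a rational curve with three fixed points is fixed. When its neighbour is fixed, the node has a nontrivial eigenvalue of order $\le6$ and contributes $\ge1/2$. This proves the claim.

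A component $w$ carries at most $n_w\le3d_w$ elliptic tails. Hence the total loss is at least $d(\sigma)/16$, and $32\pi<101$. $\square$

\

These automorphisms arise as follows. Suppose a polydisc with coordinates $(z,s)$ maps to the coarse moduli space, and $\{z\neq0\}$ maps to smooth curves without automorphisms. Near a general point of $\{z=0\}$, stable reduction gives a curve $C$ with a monodromy automorphism $\sigma$. By equivariance the map takes the form
\begin{equation}\label{eq:local}
u_j=z^{a_j}f_j(z,s),\qquad f_j\text{ holomorphic}.
\end{equation}

\subsection{A slope inequality}

The next lemma combines higher Gaussian maps \cite{Wa} with semipositivity.

\begin{lem}\label{lem:slope}
Let $C$ be a smooth curve whose genus $\gamma$ and gonality are at least $10^5$, and whose Jacobian has endomorphism ring $\bZ$. If $C$ is a fibre of a family of stable curves over a complete irreducible curve $B$, then
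$$(25\lambda-4\delta-19\delta_1)\cdot B\ge0.$$
\end{lem}
{\em proof:} Put $m=110$ and let $\Delta\subset C\times C$ be the diagonal. We first show that $L=K_{C\times C}-m\Delta$ is nef and big. It has positive square, and positive degree on $\Delta$ and on the fibres. These curves generate the N\'eron--Severi group. So any other irreducible curve $T$ has degrees $a,b\ge1$ over the factors and a valence $v\in\bZ$, with
$$T\cdot\Delta=a+b+2\gamma v,\qquad T^2=2ab-2\gamma v^2.$$
If $L\cdot T<0$ then $a+b<2mv$. Adjunction gives
$$2\gamma v^2\le 2ab+(2\gamma-2)(a+b)<2m^2v^2+4\gamma mv,$$
so $0<v<4m$. The divisors $T(x)+vx$, $x\in C$, are linearly equivalent and have degree $<8m^2+4m<10^5$. This contradicts the bound on the gonality.

Kawamata--Viehweg vanishing now gives $H^1(2K_{C\times C}-m\Delta)=0$. Let $\pi$ be the universal curve. The bundle $\cV=\pi_*\omega^2$ is nef on $\ocM_\gamma$ \cite[Theorem 4.3]{Ko}. Over $\mathcal{M}_\gamma$, restriction to $m\Delta$ maps $\cV\otimes\cV$ to a bundle of some rank $N$, filtered by the $\pi_*\omega^{4+j}$ with $0\le j<m$. It is surjective at $C$. We obtain a map
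\begin{equation}\label{eq:gauss}
\wedge^N(\cV\otimes\cV)\ra\otimes_{j<m}\det\pi_*\omega^{4+j}
\end{equation}
that is nonzero at $C$.

Consider a disc transverse to the boundary at a general point, with node $xy=t$. Near the node, a section of $\cV\otimes\cV$ is a power series $\phi(x_1,y_1,x_2,y_2)$ times $(dx_1/x_1)^2(dx_2/x_2)^2$. In $\phi(x,y,e^ux,e^{-u}y)$, the coefficient of $x^ay^b$ is a Laurent polynomial in $e^u$ with exponents in $[-b,a]$. If it is nonzero, it vanishes to order $\le a+b$ at $u=0$. So when $\phi$ vanishes to order $j$ on the diagonal, its leading coefficient lies in $(x,y)^j$.

This is a condition of colength $\binom{j+1}{2}$ on $\pi_*\omega^{4+j}$. Indeed, the components of the central fibre have positive geometric genus, so $(x,y)^j\omega^{4+j}$ has no $H^1$ there. Choosing a basis of $\cV\otimes\cV$ adapted to the order of vanishing on the diagonal, we see that (\ref{eq:gauss}) extends to $\ocM_\gamma$ with values in
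$$\sum_{j<m}\Big(\lambda+\tbinom{j+4}{2}\kappa-\tbinom{j+1}{2}\delta\Big)=2885630\,\lambda-462275\,\delta.$$
Write this as $a\lambda-b\delta$; note that $a/b<25/4$.

Let $e$ be the order of vanishing of the extended map along $\delta_1$. A line bundle on a curve that receives a nonzero map from a nef bundle has degree $\ge0$. Pencils of plane cubics cover $\delta_1$ and have $(\lambda,\delta,\delta_1)=(1,11,-1)$, so $e\ge11b-a>19b/4$. Likewise $(a\lambda-b\delta-e\delta_1)\cdot B\ge0$. Since $\lambda$ and $\delta_1$ are nonnegative on $B$, the lemma follows. $\square$

\subsection{Uniruled subvarieties}

For $k=1$ the following is due to Farkas \cite[Corollary 1.4]{Fa1}, with an explicit constant. We need all $k$, because a family over a rational curve may permute components.

\begin{prop}\label{prop:uniruled}
There is an $\epsilon>0$ such that for $\gamma$ sufficiently large and all $k\ge 1$, every uniruled subvariety of $\Sym^k\oM_\gamma$ meeting $\Sym^kM_\gamma$ has codimension $>\epsilon\gamma$.
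\end{prop}
{\em proof:} Suppose $V$ is uniruled of codimension $r\le\epsilon\gamma$. Curves whose Jacobian has extra endomorphisms depend on at most $2\gamma-2$ parameters \cite{CGT}, and $d$-gonal curves on at most $2\gamma+2d-5$. So a very general point of $V$ is a disjoint union of curves satisfying Lemma~\ref{lem:slope}, and this union has no automorphisms.

Take a generically finite dominant morphism $\bP^1\times T\ra V$ and a very general $s\in T$. Let $\beta:B\ra\bP^1\times\{s\}$ be a finite cover carrying a family $\cC$ of stable curves, each with $k$ connected components. From now on divisor classes denote their degrees on $B$, summed over these components. Lemma~\ref{lem:slope} gives
\begin{equation}\label{eq:K}
K=13\lambda-2\delta\ge\lambda/2+6\delta_1.
\end{equation}

Evaluating quadratic differentials at a point of a curve defines a tangent vector to the moduli stack, with values in $\omega^2$. These vectors span the tangent space. Wedge $r$ of them with the top exterior power of the differential of $\bP^1\times T\ra V$. On the $r$-fold fibre product of $\cC$ over $B$ we get a nonzero rational section $\Psi$ of
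$$\beta^*\cO(-2)\otimes\cO(-K)\otimes\omega_1^2\otimes\cdots\otimes\omega_r^2,$$
regular on the general fibre. We intersect its divisor with the product of the nef classes $\omega_i/k(2\gamma-2)$. This yields
\begin{equation}\label{eq:poles}
-2\deg\beta-K+\frac{r\kappa}{k(\gamma-1)}\ge-\sum_{b\in B}\mathrm{pole}_b.
\end{equation}
Here $\mathrm{pole}_b$ is the expected order of the pole of $\Psi$ along $v_1\times\cdots\times v_r$, when components $v_i$ of $\cC_b$ are chosen independently with probabilities proportional to $d_v$.

Fix $b$, with monodromy $\sigma$. We normalize orders so that the coordinate $z$ on $\bP^1$ has order one. Write $\delta_b$ and $\delta_{1,b}$ for the local intersection numbers in this normalization. If $\sigma=1$ there is no pole, so assume $\sigma\neq1$.

By Laplace expansion, $\Psi$ is a sum of terms
$$\pm\frac{\bigwedge_{j\in J}du_j}{dz\wedge ds}\cdot\det\big(du_j(x_i)\big)_{j\notin J,\ i\le r},$$
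where in the second factor $du_j$ is viewed as a quadratic differential. By (\ref{eq:local}) the first factor has order $\ge\sum_{j\in J}a_j-1$. If $x_i$ lies on a fixed component, equivariance shows that $du_j(x_i)$ has order $\ge a_j$. Thus if exactly $\ell$ of the $v_i$ are moved,
$$\ord\,\Psi\ge\max(-1,\ \age(\sigma)-1-\ell).$$

If $\sigma$ moves an elliptic tail attached to a fixed component, then $\delta_{1,b}\ge1/6$ and $\mathrm{pole}_b\le6\delta_{1,b}$. If $d=d(\sigma)\ge2\gamma-2$, Lemma~\ref{lem:age} shows there is no pole, since $\epsilon$ is small.

In the remaining case every connected component contains a fixed component, and $\age(\sigma)\ge1$. A pole then requires $\ell\ge1$ and $2\ell>\age(\sigma)$, so $\ell\ge j:=\lceil d/202\rceil$. The probability of this is at most
$$\binom rj\Big(\frac{d}{2\gamma-2}\Big)^j\le\eta^j\le\frac{\eta}{j},\qquad\text{where }\eta=\frac{275\,r}{\gamma-1}\le\frac12.$$
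Some node joins a fixed component to a moved one. By Hurwitz's bound, $\sigma$ has order $\le42d$ on the latter. Applying (\ref{eq:local}) to the parameter of this node gives $\delta_b\ge1/(42d)\ge1/(8484j)$. Hence $\mathrm{pole}_b\le8484\,\eta\,\delta_b$.

Now (\ref{eq:K}), (\ref{eq:poles}) and $\kappa,\delta\le12\lambda$ give
$$2\deg\beta+\frac{\lambda}{2}\le12\Big(\frac{r}{\gamma-1}+8484\,\eta\Big)\lambda.$$
This is impossible when $\epsilon$ is small. $\square$

\subsection{Cores and pieces}

\begin{defn}
A {\em datum} consists of a smooth curve $Y$, called the {\em core}, with connected components $Y_j$ of genus $\gamma_j$; disjoint ordered subsets $P_i\subset Y$ of cardinality $n_i\ge1$; and integers $h_i\ge0$ with $(h_i,n_i)\neq(0,1)$. Its {\em type} is the list of pairs $(h_i,n_i)$ and its {\em defect} is $c=\sum(h_i+n_i-1)$.

Put $F=\prod\ocM_{h_i,n_i}$. A point $Z=(Z_i)$ of $F$ gives a stable curve $Y\cup Z$, in which the {\em piece} $Z_i$ is attached along $P_i$. By convention $\ocM_{0,2}$ is a point, and attaching it means identifying two points of $Y$. We require that $Y\cup Z$ be connected, that $Y$ have no automorphisms, and that all $\gamma_j>c$.
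\end{defn}

The genus $g$ of $Y\cup Z$ satisfies $g-1=\sum(\gamma_j-1)+c$, and $\sum n_i\le2c$. The core consists of the components of geometric genus $>c$. Hence $F$ is a closed substack of $\ocM_g$, and any two such substacks are disjoint or nested. The restriction of $D$ to $F$ is the sum of the classes $D$ on the factors.

\begin{prop}\label{prop:vertical}
There is a constant $\mu\ge 12$ with the following property. Suppose $r\ge1$ and all $\gamma_j\ge\mu(c+r)$. Let $Y$ lie outside a suitable countable union of subvarieties of codimension $>r$ in $\prod M_{\gamma_j}$. Then for every datum with core $Y$ and defect $c$, each rational curve in $\oM_g$ that meets $F$ is contained in $F$.
\end{prop}
{\em proof:} For large $\mu$ we may assume that $Y$ has no automorphisms and that each $Y_j$ has gonality $>2c$. Let $R$ be a rational curve through $Y\cup Z$. After a base change, take the corresponding family and normalize it along the nodes that persist.

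Fix a core component. It lies in the specialization of a smooth curve of some genus $\gamma$. Suppose the general member of $R$ has $k$ components of geometric genus $\gamma$. They define a map from the normalization of $R$ to $\Sym^k\oM_\gamma$. Since $\gamma>c$, each of their specializations contains a core component. If $I$ indexes all the core components so obtained, then
$$k(\gamma-1)\le\sum_{j\in I}(\gamma_j-1)+c.$$
Indeed, $c$ is the genus of the curve obtained by attaching all the pieces to one line. This genus cannot increase on passing to a connected subcurve of a partial normalization.

Suppose the map is nonconstant. Its image lies in one of countably many uniruled subvarieties. By Proposition~\ref{prop:uniruled} these have dimension less than
$$3k(\gamma-1)-\epsilon\gamma\le\dim\prod_{j\in I}M_{\gamma_j}+3c-\epsilon\gamma.$$
A point of such a subvariety allows only finitely many possibilities for $(Y_j)_{j\in I}$. If $\epsilon\mu\ge3$, the cores arising in this way lie in countably many subvarieties of codimension $>r$. We exclude them.

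All these maps are then constant, so the general member of $R$ has core $Y$ and defect $c$. Its attaching points form a divisor of degree $\le2c$ on $Y$, parametrized by a rational curve. By the assumption on gonality this divisor is constant. Thus $R$ lies in a locus $F'$ with core $Y$. Since $F'$ meets $F$, they are equal. $\square$

\section{Formal geometry}
\subsection{Changing the core}\label{subsect:frames}

Fix a type with $c\ge1$. We compare the formal neighbourhoods of $F$ for different cores. The construction is a form of the uniformization of moduli spaces by vector fields on a punctured curve \cite{BS}.

Let $R$ be a Noetherian $\bC$-algebra, complete with respect to an ideal $J$. Consider a morphism $\Spec R\ra\ocM_g$ carrying $\Spec R/J$ into $F$. This is a deformation of a curve $Y\cup\cZ$ over $R/J$. The curve $Y^\circ=Y-\cup P_i$ is smooth and affine, so the induced deformation of $Y^\circ$ is trivial modulo each $J^n$.

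A {\em framing} is a compatible system of trivializations that is the identity modulo $J$. Let $\fv$ be the Lie algebra of vector fields on $Y^\circ$. If $\tau$ is one framing, the others are the $\tau\exp(\xi)$ with $\xi\in\fv\,\widehat{\otimes}\,J$.

Let $Y'$ be another core with marked points of the same type. Choose a smooth affine curve $V$, \'etale over $Y$ and $Y'$, in which each marked point has exactly one preimage, the same for both maps. For example, shrink the fibre products over $\bA^1$ of local coordinates at the marked points.

The map $V\cup\cZ\ra Y\cup\cZ$ is \'etale, and is an isomorphism over the complement of $Y^\circ$. By \'etale gluing, a framed deformation of $Y\cup\cZ$ is the same as a formal deformation of $V\cup\cZ$ trivialized over $V^\circ$. This description does not involve $Y$. Therefore {\em framed families with core $Y$ are equivalent to framed families with core $Y'$}, compatibly with base change. The equivalence preserves the smoothing parameters of the nodes up to units. We fix $V$ and speak simply of framed families.

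A framed family determines a morphism to each of the following {\em ambient spaces} $\cA$, all of which contain $F$.
\begin{enumerate}
\item The stack $\ocM_g$, for a datum of the given type.
\item A product $\prod\ocM_{g_i}$, with a separate core for each piece.
\item The {\em linear model} $\cT=\prod\cT_{h_i,n_i}$. Here $\cT_{h,n}\ra\ocM_{h,n}$ is the total space of the sum of the tangent lines at the marked points, and $\cT_{0,2}=\bA^1$.
\end{enumerate}

In the third case the core is a union of lines, one for each marked point. Each line is attached at $0$ and carries a nonzero tangent vector at $\infty$. Contracting the lines carries these vectors to tangent vectors at the marked points. At a node $xy=q$, with $y$ the coordinate on the line, $\partial/\partial(1/y)$ goes to $q\,\partial/\partial x$. This identifies the formal deformations with the completion of $\cT$ along its zero section $F$. Framings must now preserve the tangent vectors, so $\fv$ consists of the vector fields vanishing doubly at $\infty$. Note that
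\begin{equation}\label{eq:sectionsT}
\Gamma(\cT_{h,n},mD)=\bigoplus_{a_1,\ldots,a_n\ge0}\Gamma\big(\ocM_{h,n},mD+\textstyle\sum a_i\psi_i\big).
\end{equation}

\subsection{Coefficient ideals}

\begin{defn}
Let $M$ be a line bundle on $F$. A {\em formal section} of $M$ assigns to each framed family over $(R,J)$ an invertible $R$-module $L$, an element $s\in L$, and an isomorphism of $L/JL$ with the pull-back of $M$. These are to be compatible with base change.
\end{defn}

A section of a line bundle on one ambient space gives a formal section of its restriction to $F$. On another ambient space this is no longer a section, since it depends on the framing. We remove the dependence by differentiating, somewhat as in \cite{EKL}.

\begin{lem}\label{lem:coeff}
Let $s$ be a formal section of $M$, and let $\widehat{\cA}$ be the completion of an ambient space along $F$. There is a coherent ideal $\fb$ on $\widehat{\cA}$ such that:
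\begin{enumerate}
\item For every framed family, $s\in\fb L$. The class of $s$ in $M\otimes(\fb R/J\fb R)$ depends only on the morphism $\Spec R\ra\cA$.
\item Let $W\ra\widehat{\cA}$ be a morphism of formal stacks for which $\fb\cO_W=\cO_W(-E)$ is invertible. Then $M-E$ has degree $\ge0$ on every complete curve in $W$.
\end{enumerate}
\end{lem}
{\em proof:} Let $(R,J)$ be the completion of an affine \'etale chart on which $M$ is trivial. Choose a framing $\tau$, and fix a basis $v_1,v_2,\ldots$ of $\fv$. Over $R[[u_1,\ldots,u_n]]$, with ideal $(J,u_1,\ldots,u_n)$, we have the framing $\tau\exp(u)$, where $u=\sum u_iv_i$. Trivialize the modules $L$ compatibly as $n$ grows, lifting the trivialization of $M$. Then $s$ becomes a series
$$s(u)=\sum_I c_Iu^I,\qquad c_I\in R.$$
Let $\fb$ be the ideal generated by the $c_I$.

Locally, any framed family is pulled back from such a chart and has framing $\tau\exp(\xi)$. The value of $s$ on it is $\sum c_I\xi^I$. To see this, work modulo a power of its ideal $J$, where $\xi$ involves finitely many $v_i$, and use base change. As $\xi\equiv0$ modulo $J$, the value lies in $\fb$ and is congruent to $c_0$ modulo $J\fb$. This gives the first assertion on the chart.

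On the overlap of two charts we have $\tau'=\tau\exp(\xi)$. Write $\exp(\xi)\exp(u)=\exp(\xi*u)$, so that $\xi*u\equiv u$ modulo $J$. Then
\begin{equation}\label{eq:transition}
s'(u)=\varepsilon(u)\,s(\xi*u)\equiv\varepsilon(u)\,s(u)\pmod{J\fb}.
\end{equation}
Here $\varepsilon$ is a unit that reduces modulo $(J,u)$ to the transition function of $M$. Hence $\fb'\subset\fb$, and by symmetry the ideals glue.

Let $B\subset W$ be a complete irreducible curve and $e$ a local equation of $E$. The functions $c_I/e$ do not all vanish on $B$, whereas $J$ does. Choose $I$ of least degree such that $c_I/e$ is nonzero on $B$. By (\ref{eq:transition}), this function transforms as a section of $M-E$ on $B$. So the degree is nonnegative. $\square$

\section{Birational geometry}
\subsection{The graph of the log canonical map}

Let $g\ge24$. For $\alpha>9/11$ we have $\oM_g(\alpha)=\oM_g$ \cite{CH}. For $\alpha<1$, $D$ is the pull-back of the log canonical divisor of a klt pair on $\oM_g$, and $\oM_g(\alpha)$ is its log canonical model \cite{BCHM}.

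Let $\cG\ra\ocM_g$ be the normalized blow-up of the base ideal of $|mD|$. Its coarse space $G$ is the normalized graph of the birational map, and we have
$$\oM_g\stackrel{p}{\longleftarrow}G\stackrel{q}{\longrightarrow}\oM_g(\alpha),\qquad p^*D=q^*H+N,$$
with $H$ ample and $N$ effective and $q$-exceptional. The fibres of a proper birational morphism onto a klt pair are rationally chain connected \cite{HMc}; this applies to $q$.

\begin{defn}
A datum, or its locus $F$, is {\em ordinary} if $p^{-1}(F)$ is a union of fibres of $q$. We then write $S(F)=q(p^{-1}(F))$.
\end{defn}

\begin{prop}\label{prop:ordinary}
Suppose $r\ge 1$ and all $\gamma_j\ge\mu(c+r)$. Every datum of defect $c$ whose core avoids a certain closed subset of codimension $>r$ in $\prod M_{\gamma_j}$ is ordinary.
\end{prop}
{\em proof:} By Proposition~\ref{prop:vertical}, the cores of the other data lie in a countable union of subvarieties of codimension $>r$. They form a constructible set, so their closure has codimension $>r$. $\square$

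\

If $c=0$ then $F$ is a point. When it is ordinary, the fibres of $q$ over $S(F)$ are finite, so $N$ misses $p^{-1}(F)$. The curve then survives and $S(F)$ is a point. In the constructions below we may therefore assume $c\ge1$.

An {\em arc} $\rho$ is a framed family over $(\bC[[t]],(t))$. Let $\nu(\rho)$ be the order of the base ideal of $|mD|$ along $\rho$, divided by $m$. This is the order of $N$ along the lift of $\rho$ to $\cG$, and it may be infinite.

The next lemma is the key point: a formal section, wherever it comes from, satisfies the base conditions imposed on global sections. The statement and proof apply equally to a product of ordinary data in $\prod\ocM_{g_i}$.

\begin{lem}\label{lem:negativity}
Let $F$ be ordinary and $s$ a formal section of $mD|_F$, with coefficient ideal $\fb$ on the completion of $\ocM_g$. Then $\fb\cO_{\cG}\subset\cO_{\cG}(-mN)$ along the preimage of $F$. In particular, $\ord_\rho s\ge m\nu(\rho)$ for every arc.
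\end{lem}
{\em proof:} Take a finite surjection $W\ra\cG$ from a normal projective variety. Since $\cG$ is normal, it suffices to prove the inclusion on $W$. Let $W\ra W_0\ra\oM_g(\alpha)$ be the Stein factorization. Let $w\in W_0$ lie over $S(F)$, and put $W_w=W\times_{W_0}\Spec\widehat{\cO}_{W_0,w}$.

As $F$ is ordinary, the whole closed fibre of $W_w$ maps into $F$. So $\fb$ generates an ideal on its formal neighbourhood. By Grothendieck's existence theorem this comes from an ideal on $W_w$, which we may assume nonzero. Let $E$ be the divisor it defines on its normalized blow-up.

On the closed fibre, $mD$ and $mN$ are numerically equivalent. By Lemma~\ref{lem:coeff}, $mN-E$ is nef there. Since $N$ is exceptional, the push-forward of $E-mN$ to $\Spec\widehat{\cO}_{W_0,w}$ is effective. For a projective birational morphism of normal excellent schemes, a divisor with effective push-forward whose negative is relatively nef is itself effective. This is the negativity lemma \cite[\S2]{BMP}. Thus $E\ge mN$. $\square$

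\subsection{A local formula for the fixed part}

For an arc $\rho$ in $\cT_{h,n}$ centred on the zero section, put
$$\nu_{h,n}(\rho)=\inf\Big\{\frac{\ord_\rho s}{m}:\ m>0,\ s\in\Gamma(\cT_{h,n},mD)\Big\}.$$
By (\ref{eq:sectionsT}) this involves only $\ocM_{h,n}$. We have $\nu_{0,2}=0$.

\begin{thm}\label{thm:local}
Let $F\subset\ocM_g$ be ordinary. Let $\rho$ be an arc, and $\rho_i$ the arcs it induces in the $\cT_{h_i,n_i}$. Then
$$\nu(\rho)\le\sum_i\nu_{h_i,n_i}(\rho_i).$$
Equality holds if the generic fibre of $\rho$ in $\ocM_g$ is smooth and survives.
\end{thm}
{\em proof:} By the K\"unneth formula, the sum is the analogous infimum over sections on $\cT$. These are formal sections, so the inequality follows from Lemma~\ref{lem:negativity}.

For the converse, fix an ample line bundle $A$ on $\oM_g$. The generic point of $\rho$ is outside the augmented base locus, so some section of some $m_0D-A$ is nonzero along $\rho$. Multiply it by a general section of $mD$, and put $M=(m+m_0)D$. We get a formal section of $(M-A)|_F$. Its coefficient ideal $\fb$ on $\widehat{\cT}$ satisfies
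$$\ord_\rho\fb\le m\nu(\rho)+e,$$
with $e$ independent of $m$.

Let $\cI$ be the ideal of $F$ in $\widehat{\cT}$. Since $\rho$ smooths the nodes, $\ord_\rho\cI$ is finite. Blow up $\fb\cI$, and let $E$ and $E'$ be the divisors defined by $\fb$ and $\cI$. The stack $E'$ has a projective coarse space, and on it:
\begin{itemize}
\item $M-A-E$ is nef, by Lemma~\ref{lem:coeff};
\item $-E'$ is nef, as $\cI/\cI^2$ is a sum of cotangent lines and trivial bundles;
\item $kA-E-E'$ is ample for large $k$.
\end{itemize}
Hence $M'=k(M-E)-E-E'$ is ample on $E'$.

Choose $l$ divisible by the orders of all stabilizers, and let $j$ be a large multiple of $l$. Then $jM'$ is globally generated on $lE'$. Fujita vanishing \cite[1.4.35]{Lz} on the coarse space gives
$$H^1(lE',\,jM'-ilE')=0\qquad\text{for all }i\ge0.$$
So a section of $jM'$ that is nonzero at the centre of $\rho$ lifts to all infinitesimal neighbourhoods of $E'$. By the theorem on formal functions it gives a section of $jkM$ on $\widehat{\cT}$. Its order along $\rho$ is
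$$j\big((k+1)\,\ord_\rho\fb+\ord_\rho\cI\big).$$
Truncating the expansion in the fibre coordinates of $\cT$ at high degree, we get a section on $\cT$ with the same order. Divide by $jk(m+m_0)$, then let $k$, and afterwards $m$, tend to infinity. $\square$

\begin{cor}\label{cor:survive}
Let $F$ be ordinary and $Z=(Z_i)\in F$.
\begin{enumerate}
\item $Y\cup Z$ lies in the stable base locus of $D$ if and only if some $Z_i$ does.
\item If $D|_F$ is effective, then $F\dashrightarrow\oM_g(\alpha)$ is the map to $\prod\oM_{h_i,n_i}(\alpha)$ followed by a finite morphism.
\item $Y\cup Z$ survives in $\oM_g(\alpha)$ if and only if each $Z_i$ survives in $\oM_{h_i,n_i}(\alpha)$.
\end{enumerate}
\end{cor}
{\em proof:} Apply the inequality of Theorem~\ref{thm:local} to arcs contained in $F$, with their obvious framings. It shows that along each such arc, the complete system $|mD|_F|$ and the subsystem restricted from $\ocM_g$ vanish to the same order. This proves (1).

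When $D|_F$ is effective, it also shows that the two systems have the same fixed part on the normalized proper transform $\widetilde F$ of $F$ in $G$. So the section ring of $D|_F$ is that of $q^*H$ on $\widetilde F$. Its Proj is the Stein factorization of $\widetilde F\ra\oM_g(\alpha)$, which proves (2).

If each $Z_i$ survives, then $Y\cup Z$ is outside the base locus and is isolated in its fibre on $F$. The whole fibre of $q$ lies over $F$, so Zariski's main theorem shows that $Y\cup Z$ survives. The converse follows from (2) by restriction. $\square$

\begin{cor}\label{cor:divisors}
There is a $g_0$ such that the following holds for all $g\ge g_0$ and all $\alpha$. The divisors contracted by $\oM_g\dashrightarrow\oM_g(\alpha)$ are exactly the $\delta_h$, $1\le h\le g/2$, for which $D$ is not big on $\ocM_{h,1}$. These have $h\le18$. The multiplicity of $\delta_h$ in the fixed part $N$ is
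$$\inf\{a\in\bQ_{\ge0}: D+a\psi\text{ is effective on }\ocM_{h,1}\},$$
independently of $g$.
\end{cor}
{\em proof:} We use Proposition~\ref{prop:ordinary} with $r=1$. Smooth curves outside a subset of codimension two survive. So do the general points of $\delta_0$ and of $\delta_h$ for $h\ge2\mu$, where the only piece has type $(0,2)$.

For $h<2\mu$, take the component of genus $h$ as a piece. Corollary~\ref{cor:survive} decides whether $\delta_h$ is contracted. Its multiplicity is given by Theorem~\ref{thm:local} and (\ref{eq:sectionsT}), applied to a general arc transverse to $\delta_h$ at a very general point.

Finally, $\oM_h$ is of general type for $h\ge19$ \cite{HaMu,EH,FJP,Fa2} and $\psi$ is big, so $D$ is big on $\ocM_{h,1}$ for these $h$. $\square$

\begin{rem}
On $\ocM_{1,n}$ the class $D$ is proportional to $s\lambda+\psi-\delta$, with $s=13/(2-\alpha)$. Smyth \cite{Sm} shows that this is big exactly when $s>12-n$, and he identifies its models. By Corollary~\ref{cor:survive}, a general elliptic curve attached to a general core at five general points survives exactly when $\alpha>1/7$. So $1/7$ is a critical value in every large genus. For $n\ge6$ and $g$ large, the canonical model contains a finite birational image of Smyth's space of $5$-stable $n$-pointed curves.
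\end{rem}

\subsection{The schemes $S_{h,n}(\alpha)$}

\begin{prop}\label{prop:transfer}
Let $F$ and $F'$ be ordinary and of the same type; either may be a product of ordinary data. Then $S(F)$ and $S(F')$ have isomorphic seminormalizations.
\end{prop}
{\em proof:} Identify the framed families as in \S\ref{subsect:frames}, and use primes for the second ambient space. Lemma~\ref{lem:negativity}, applied in both directions, gives $\nu(\rho)=\nu'(\rho)$ for every arc. An arc with $\nu(\rho)<\infty$ thus has a limit in each of the two models. Let $\Sigma\subset S(F)\times S(F')$ be the set of pairs of limits.

Let $s_0,\ldots,s_l$ be a basis for the sections of $mD'$, viewed as formal sections. Let $\cG_F$ be the reduced preimage of $F$ in $\cG$. By Lemmas~\ref{lem:coeff}(1) and~\ref{lem:negativity}, dividing by an equation of $mN$ turns $s_i$ into a well-defined section $\bar s_i$ of $mq^*H$ on $\cG_F$. Its value at the centre of an arc is the limit of this quotient along the arc, for any framing.

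Every point of $\cG_F$ is the centre of an arc with $\nu=\nu'<\infty$. So the $\bar s_i$ have no common zero. They define a morphism $\theta:p^{-1}(F)\ra S(F')$, which takes the centre of an arc to its limit in the second model. Since $\theta^*H'=q^*H$, the morphism $\theta$ is constant on the fibres of $q$, which are connected.

Thus $\Sigma$ is the image of $(q,\theta)$. It is closed and maps bijectively to $S(F)$, and by symmetry also to $S(F')$. In characteristic zero, a finite bijective morphism induces an isomorphism of seminormalizations. $\square$

\begin{defn}
$S_{h,n}(\alpha)$ is the seminormalization of $S(F)$, for an ordinary datum with a single piece of type $(h,n)$.
\end{defn}

Such data exist by Proposition~\ref{prop:ordinary}. The result is a connected reduced projective scheme, possibly reducible, that depends on neither $g$ nor $Y$.

For $\alpha>9/11$ we have $S_{h,n}(\alpha)=\oM_{h,n}$. Corollary~\ref{cor:survive} gives $S_{0,n}(\alpha)=\oM_{0,n}$ for all $\alpha$. For a piece of type $(1,1)$ and $\alpha\le9/11$, Theorem~\ref{thm:local} gives $N=(9-11\alpha)\delta_1$ near $F$. Then $D-N$ has degree zero on $F$, so $S_{1,1}(\alpha)$ is a point.

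\subsection{Application to $\oM_g(\alpha)$}

\begin{thm}\label{thm:main}
For every $k\ge1$ there are integers $c(k)$ and $g(k)$ such that the following holds for all $g\ge g(k)$ and all $\alpha\in\bQ\cap[0,1]$.
\begin{enumerate}
\item Outside a closed subset of codimension $>k$, $\oM_g(\alpha)$ is covered by the sets $S(F)$, where $F$ is ordinary of defect $\le c(k)$.
\item These sets are disjoint or nested, and distinct loci $F$ of the same defect give disjoint sets.
\item For each of them there is a bijective morphism
$$\prod_i S_{h_i,n_i}(\alpha)\longrightarrow S(F).$$
\end{enumerate}
\end{thm}
{\em proof:} Assertion (2) holds for the loci $F$. It passes to the $S(F)$ because $p^{-1}(F)$ is a union of fibres of $q$. For (3), compare $F$ with a product of data having one piece each, using Proposition~\ref{prop:transfer}. A product of seminormal complex varieties is seminormal \cite{GT}.

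We turn to (1). Let $W\subset\oM_g(\alpha)$ be irreducible of codimension $\le k$. We claim that some irreducible subvariety of $G$ dominates both $W$ and a subvariety $V\subset\oM_g$ of codimension at most $r=1700k$. We may assume that $W$ is a proper subvariety and $\alpha\le9/11$.

The minimal log discrepancy at a closed point is at most the dimension \cite{La}. At a general point of $W$ it exceeds the value at the generic point by $\dim W$ \cite{Am}. So there is a prime divisor $E$ over $\oM_g(\alpha)$ with centre $W$ and log discrepancy $\le k$. Since $N\ge0$, its log discrepancy for the pair on $\oM_g$ is also $\le k$.

That number equals $A-\alpha\,\ord_E\delta$, where $A-1$ is the order along $E$ of a local generator of $K_{\ocM_g}$. As $\delta$ has normal crossings, $\ord_E\delta\le A$. Therefore $A\le11k/2$.

Let $V$ be the centre of $E$ on $\oM_g$. At a general point of $E$, with local equation $z$, use (\ref{eq:local}). It gives $A\ge\sum_j\ord_E u_j$. The image of $E$ in the deformation space is a smooth germ of dimension $\dim V$ inside the fixed locus of $\sigma$. Choose the invariant coordinates so that this germ is a coordinate subspace. Each invariant coordinate vanishing on it has order $\ge1$. By Lemma~\ref{lem:age},
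$$A\ge\age(\sigma)+\mathrm{codim}\,V-3d(\sigma)\ge\mathrm{codim}\,V-302\,\age(\sigma).$$
Since also $A\ge\age(\sigma)$, we get $\mathrm{codim}\,V\le303A\le r$. The centre of $E$ on $G$ proves the claim.

A general curve in $V$ has at most $r$ nodes, hence at most $r+1$ components. List their geometric genera as $\gamma_1\le\gamma_2\le\cdots$. Let $i$ be the first index with
$$\gamma_i\ge\mu(2r+\gamma_1+\cdots+\gamma_{i-1}).$$
The genera preceding such an index sum to less than $b=2r(\mu+1)^{r+1}$. So $i$ exists once $g\ge g(k):=r+b$.

Take the normalizations of the components of index $\ge i$ as the core. The defect satisfies
$$c\le r+\gamma_1+\cdots+\gamma_{i-1}\le c(k):=r+b,$$
and every core component has genus $\ge\mu(c+r)$. As the curve varies in $V$, its core sweeps out a subvariety of codimension $\le r$ in $\prod_{j\ge i}M_{\gamma_j}$. By Proposition~\ref{prop:ordinary} the general point of $V$ lies in an ordinary $F$. Hence the general point of $W$ lies in some $S(F)$.

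The union of the $S(F)$ of defect $\le c(k)$ is constructible. We have shown that it contains the general point of every subvariety of codimension $\le k$. The closure of its complement therefore has codimension $>k$. $\square$

\begin{thebibliography}{AFSW}

\bibitem[ADLW]{ADLW} K. Ascher, K. DeVleming, Y. Liu, and X. Wang, Hassett--Keel program in genus four, arXiv:2504.20312.

\bibitem[AFS]{AFS} J. Alper, M. Fedorchuk, and D. Smyth, Singularities with $\mathbb{G}_m$-action and the log minimal model program for $\oM_g$, {\em J. Reine Angew. Math.} {\bf 721} (2016).

\bibitem[AFSW]{AFSW} J. Alper, M. Fedorchuk, D. Smyth, and F. van der Wyck, Second flip in the Hassett--Keel program: a local description, {\em Compos. Math.} {\bf 153} (2017), and its two sequels by the first three authors.

\bibitem[Am]{Am} F. Ambro, On minimal log discrepancies, {\em Math. Res. Lett.} {\bf 6} (1999).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, and J. McKernan, Existence of minimal models for varieties of log general type, {\em J. Amer. Math. Soc.} {\bf 23} (2010).

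\bibitem[BCL]{BCL} S. Boucksom, S. Cacciola, and A. F. Lopez, Augmented base loci and restricted volumes on normal varieties, {\em Math. Z.} {\bf 278} (2014).

\bibitem[BMP+]{BMP} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, and J. Witaszek, Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic, {\em Publ. Math. IH\'ES} {\bf 138} (2023).

\bibitem[BS]{BS} A. Beilinson and V. Schechtman, Determinant bundles and Virasoro algebras, {\em Comm. Math. Phys.} {\bf 118} (1988).

\bibitem[CGT]{CGT} C. Ciliberto, G. van der Geer, and M. Teixidor i Bigas, On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms, {\em J. Algebraic Geom.} {\bf 1} (1992).

\bibitem[CH]{CH} M. Cornalba and J. Harris, Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 21} (1988).

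\bibitem[EH]{EH} D. Eisenbud and J. Harris, The Kodaira dimension of the moduli space of curves of genus $\ge23$, {\em Invent. Math.} {\bf 90} (1987).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, and R. Lazarsfeld, Local positivity of ample line bundles, {\em J. Differential Geom.} {\bf 42} (1995).

\bibitem[Fa1]{Fa1} G. Farkas, The covering genus of the moduli space of curves, arXiv:2612.11623.

\bibitem[Fa2]{Fa2} G. Farkas, Non-abelian Brill--Noether divisors and the Kodaira dimension of $\oM_{19}$ and $\oM_{20}$, arXiv:2612.45211.

\bibitem[FJP]{FJP} G. Farkas, D. Jensen, and S. Payne, The Kodaira dimensions of $\ocM_{22}$ and $\ocM_{23}$, arXiv:2005.00622.

\bibitem[GT]{GT} S. Greco and C. Traverso, On seminormal schemes, {\em Compositio Math.} {\bf 40} (1980).

\bibitem[Ha]{Ha} B. Hassett, Classical and minimal models of the moduli space of curves of genus two, in {\em Geometric methods in algebra and number theory}, Progr. Math. 235, Birkh\"auser, 2005.

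\bibitem[HaMu]{HaMu} J. Harris and D. Mumford, On the Kodaira dimension of the moduli space of curves, {\em Invent. Math.} {\bf 67} (1982).

\bibitem[HH1]{HH1} B. Hassett and D. Hyeon, Log canonical models for the moduli space of curves: the first divisorial contraction, {\em Trans. Amer. Math. Soc.} {\bf 361} (2009).

\bibitem[HH2]{HH2} B. Hassett and D. Hyeon, Log minimal model program for the moduli space of stable curves: the first flip, {\em Ann. of Math.} {\bf 177} (2013).

\bibitem[HMc]{HMc} C. Hacon and J. McKernan, On Shokurov's rational connectedness conjecture, {\em Duke Math. J.} {\bf 138} (2007).

\bibitem[Ko]{Ko} J. Koll\'ar, Projectivity of complete moduli, {\em J. Differential Geom.} {\bf 32} (1990).

\bibitem[La]{La} A. Landi, Minimal log discrepancies are lower semicontinuous and bounded, arXiv:2611.30971.

\bibitem[Lz]{Lz} R. Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer-Verlag, 2004.

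\bibitem[Sm]{Sm} D. Smyth, Modular compactifications of the space of pointed elliptic curves II, {\em Compos. Math.} {\bf 147} (2011).

\bibitem[TV]{TV} L. Tasin and F. Viviani, The Hassett--Keel program via $\Theta$-stability, arXiv:2608.14099.

\bibitem[Wa]{Wa} J. Wahl, Gaussian maps on algebraic curves, {\em J. Differential Geom.} {\bf 32} (1990).

\end{thebibliography}
\end{document}
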